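# Limiting Newton polygons of polynomials: a resolution of Wan's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wan conjectured that the Newton polygons of the exponential sums of $f\in\mathbb Q[x]$ converge as $p\to\infty$ unless $f$ has a global permutation polynomial as a composition factor. We determine all polynomials over number fields for which the limit exists. The conjecture holds for every indecomposable polynomial. In general there are exactly two obstructions: Dickson factors, and a parity obstruction, of which $(x^5+x)^2$ is an example.

## 1. Introduction

Let $\mathbb K$ be a number field and let $f\in\mathbb K[x]$ have degree $d\ge2$. For almost every prime $\mathfrak p\mid p$, with residue field $\mathbb F_q$, the series
$$L(T)=\exp\sum_{n\ge1}\frac{T^n}{n}\sum_{x\in\mathbb F_{q^n}}\zeta_p^{\operatorname{Tr}f(x)}$$
is a polynomial of degree $d-1$. Its $q$-adic Newton polygon $\mathrm{NP}_{\mathfrak p}(f)$ lies on or above the Hodge polygon HP, whose vertices are $(k,h_k)$ with $h_k=k(k+1)/2d$. The two agree when $p\equiv1\pmod d$.

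A *global permutation polynomial* is one that permutes $\mathbb F_p$ for infinitely many $p$.

**Conjecture** (Wan, 1999; see [Y], [BFZ, Conj. 6.1], [OY, Conj. 1.1]). *For monic $f\in\mathbb Q[x]$, the limit $\lim_p\mathrm{NP}_p(f)$ fails to exist if and only if $f$ has a global permutation polynomial of degree $>1$ as a composition factor.*

**Previous results.** Zhu proved convergence for $f$ in a Zariski dense open set [Z1, Z2]. The first slope had been treated by Scholten and Zhu [SZ2], and Blache and Férard described the generic polygon [BF]. Sparse families are studied in [Y, Z1, Z3], and polynomials $P(x^s)$ in [BFZ].

Ouyang and Yang [OY] proved that a global permutation factor prevents convergence. They describe the converse as much harder, and as checked only for low degrees or few terms. The literal statement also needs some correction, since $x^4$ has no limit [Z1, Remark 1.4].

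The recent preprint [N] concerns nonvanishing of the sums. I have not been able to consult its text. It may overlap with what follows for the first slope, for which I claim no priority.

**New results.** Define the Dickson polynomial by $D_n(w+a/w,a)=w^n+(a/w)^n$. Call $f$ *exceptional* if it has one of the following forms, with $A,B\in\mathbb C[x]$ nonconstant.

* **(E1)** $A\circ x^n\circ B$, with $n\ge3$.
* **(E2)** $A\circ D_n(x,a)\circ B$, with $a\neq0$, and $n=5$ or $n\ge7$.
* **(E3)** $c+A(h(B(x))^2)$, where $A$ is an odd polynomial, $h(x)=x^eR(x^4)$ with $e$ odd, and $\deg h$ is not a perfect square.

**Theorem 1.** *The limit $\lim_{\mathfrak p}\mathrm{NP}_{\mathfrak p}(f)$ exists if and only if $f$ is not exceptional. More precisely:*

1. *If $f$ is not exceptional, there are rational numbers $\varepsilon_{k,r}$ such that, for almost all $\mathfrak p$, the vertices of $\mathrm{NP}_{\mathfrak p}(f)$ are $\big(k,\;h_k+\varepsilon_{k,r}/(p-1)\big)$, where $r=p\bmod d$.*
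2. *If $f$ is exceptional, there is $r\in(\mathbb Z/d)^\times$ such that $\mathrm{NP}_{\mathfrak p}(f)$ stays a fixed positive distance from* HP *for almost all $\mathfrak p$ with $p\equiv r\pmod d$.*

**Corollary 2.** *Wan's conjecture holds as stated for every indecomposable $f$, and for every $f$ whose degree is odd and not divisible by $9$.*

The polynomial $(x^5+x)^2$ has no limit, although it has no Dickson factor of degree $>2$.

**Method.** The starting point is the idea of Scholten and Zhu [SZ1]: Frobenius coefficients are sums over *tilings* of an integer by exponents of $f$, and the shortest tilings whose contribution survives determine the slopes. For a fixed $f$, cancellation can persist well beyond the minimal length. We therefore keep all lengths in one generating series, which modulo $p$ is a complex period of $e^{-tf}$. We then use the differential Galois group of these periods to decide when the cancellation is total.

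Schur rings were applied to polynomial monodromy by Pakovich and Muzychuk [PM]. The study of such Galois groups through the Fourier transform is due to Katz [K]. Proposition 7 is modelled on the theorem of Deligne and André that the Mumford–Tate group normalizes the connected monodromy group.

## 2. Classes and periods

Extending $\mathbb K$ and making a linear change of variable changes only finitely many polygons. So we assume that $f$ is monic and *centered*, meaning that it has no $x^{d-1}$ term. We fix an embedding $\mathbb K\subset\mathbb C$. Outside §3, $f$ may be any such complex polynomial.

### Faber polynomials

Put $u=f^{1/d}=x+O(1/x)$, and write
$$x=u+\sum_{\sigma\ge2}a_\sigma u^{1-\sigma},\qquad g=\sum_\kappa g_\kappa u^\kappa\quad(g\in\mathbb C[x]).$$
The Faber polynomial $\Phi_i\in\mathbb C[x]$ is characterized by $\Phi_i=u^i+i\sum_{l\ge1}\beta_{il}u^{-l}$. The Grunsky identity [P, §3.1] says
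$$\sum_{i,l\ge1}\beta_{il}X^iY^l=-\log\Big(1-\sum_{i,l\ge1}a_{i+l}X^iY^l\Big).\tag{1}$$

### Classes

The *classes* of $f$ are the equivalence classes in $\mathbb Z/d$ generated by the relations $i\sim-l$ whenever $\beta_{il}\ne0$.

For $\Sigma\subset\mathbb Z/d$, let $P_\Sigma$ keep the terms $u^\kappa$ with $\kappa\bmod d\in\Sigma$. A polynomial that is $O(1/u)$ vanishes. Hence $\Sigma$ is a union of classes exactly when $P_\Sigma$ preserves $\mathbb C[x]$.

Let $\zeta=e^{2\pi\sqrt{-1}/d}$. The monodromy group $\operatorname{Mon}(f)$ permutes the branches $x(\zeta^lu)$, $l\in\mathbb Z/d$, and contains the translations. On vectors of branch values, $P_\Sigma$ is the projection onto the characters indexed by $\Sigma$. By analytic continuation, it preserves $\mathbb C[x]$ exactly when it commutes with $\operatorname{Mon}(f)$. This gives four facts.

* The classes index the irreducible constituents of the permutation representation, and $\{0\}$ is a class.
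* The classes are the basic sets of a Schur ring over $\mathbb Z/d$. Indeed, the commutant of $\operatorname{Mon}(f)$ is closed under transposition and entrywise products.
* For $n\mid d$, the multiples of $n$ form a union of classes exactly when $f$ has a right factor $B$ of degree $n$. Indeed, the corresponding projection averages over blocks of size $n$.
* In that case the classes of $B$ are the images in $\mathbb Z/n$ of those of $f$. Indeed, invariant matrices on one block correspond to invariant block diagonal matrices.

We identify nonzero classes with subsets of $\{1,\dots,d-1\}$.

### Periods

For $0<j<d$ put
$$\langle\gamma_j,dg\rangle=\sum_{\kappa\equiv j\ (d)}g_\kappa\,\Gamma(1+\kappa/d)\,t^{-\kappa/d}.\tag{2}$$
By Hankel's formula, this is $\int e^{-tf}dg$ over $\gamma_j=\frac1d\sum_l\zeta^{-jl}C_l$, where $t>0$ and $C_l$ is the ray in the direction $\zeta^l$.

Let $\mu=\operatorname{diag}(j/d)$ and $Y_{ij}=\langle\gamma_j,d\Phi_i\rangle/\Gamma(1+i/d)$ for $0<i,j<d$. Then
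$$Y=Z(t)\,t^{-\mu},\qquad Z_{ij}=\delta_{ij}+\sum_{l\ge1}i\beta_{i,ld-j}\frac{\Gamma(1+j/d-l)}{\Gamma(1+i/d)}\,t^l.\tag{3}$$
The matrix $Z$ is entire of exponential type. It is block diagonal, with one block $Z_S$ for each nonzero class $S$. The matrix $Y$ is a fundamental solution of the connection on the twisted de Rham cohomology of $e^{-tf}$. Adding a constant $c$ to $f$ multiplies $Y$ by $e^{-ct}$.

Suppose $f=f_1\circ B$, with $f_1$ monic and centered and $B$ monic of degree $n$. Then $\Phi^f_{ni}=\Phi^{f_1}_i\circ B$. So the classes of $f$ that consist of multiples of $n$ are $n$ times the classes of $f_1$, and
$$Y^f_{ni,nj}=Y^{f_1}_{ij}.\tag{4}$$

Taking products defines $\langle\xi,\omega\rangle$ for a tensor $\xi$ of order $n$ in the $\gamma_j$ and a polynomial $n$-form $\omega$ on $\mathbb A^n$. With $F=f(x_1)+\dots+f(x_n)$,
$$\langle\xi,d\eta\rangle=t\langle\xi,dF\wedge\eta\rangle,\qquad \partial_t\langle\xi,\omega\rangle=-\langle\xi,F\omega\rangle.\tag{5}$$
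The *weight* of $\gamma_{j_1}\otimes\dots\otimes\gamma_{j_n}$ is $\sum j_i/d$.

Write $Y[I,J]$ for the submatrix with rows $I$ and columns $J$. For $0<k<d$ and $r\in(\mathbb Z/d)^\times$, define
$$\Delta_{k,r}(t)=\det Y[\{1,\dots,k\},\;r\cdot\{1,\dots,k\}].$$
By (3), principal minors of $Y$ are not identically zero. In particular $\Delta_{k,1}\neq0$.

## 3. From tilings to periods

**Proposition 3.** *If all $\Delta_{k,r}$ are nonzero, then conclusion 1 of Theorem 1 holds. If some $\Delta_{k,r}$ vanishes identically, then conclusion 2 holds for that $r$.*

*Proof.* We may assume $f(0)=0$. Let $p\equiv r\pmod d$ be large, let $q=p^a$, and normalize $v(p)=1$. Let $\sum\lambda_mX^m$ be the Artin–Hasse series, and let $\varpi$ be a root of its logarithm with $v(\varpi)=1/(p-1)$. Let $\hat c_\ell$ be the Teichmüller lifts of the coefficients of $f$. Put
$$\theta_n=\sum_m\varpi^m\tau(n,m),\qquad \tau(n,m)=\sum_{\sum\ell m_\ell=n,\ \sum m_\ell=m}\ \prod_\ell\lambda_{m_\ell}\hat c_\ell^{\,m_\ell}.$$
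Thus $\tau(n,m)$ is a sum over the tilings of $n$ of length $m$. It vanishes for $m<n/d$. For $m<p$ it is congruent to $[x^n]f^m/m!$ modulo $p$.

Let $M=(\theta_{pi-j})_{i,j\ge1}$. Dwork's trace formula gives
$$\det(1-TM_a)=L(T)\,(1-qT)\det(1-qTM_a),$$
where $M_a$ is a product of $a$ Frobenius conjugates of $M$. So the slopes of $L$ are the first $d-1$ slopes of $\det(1-TM_a)$.

After conjugation by a diagonal matrix with entries $\varpi^{-i/d}$, row $i$ of $M$ has valuation at least $i/d$. Let $\delta_k=\det(\theta_{pi-j})_{i,j\le k}$. The $k$-th coefficient of $\det(1-TM_a)$ is $\pm\operatorname{tr}\bigwedge^kM_a$, and it has valuation at least $ah_k$. In its expansion one term has valuation $a\,v(\delta_k)$, and all the others have valuation at least $ah_k+1/d$.

Since $a\le[\mathbb K:\mathbb Q]$ and $h_k$ is strictly convex in $k$, it suffices to prove
$$v(\delta_k)=h_k+\frac{\varepsilon_{k,r}}{p-1}\ \text{ if }\Delta_{k,r}\ne0,\qquad v(\delta_k)\ge h_k+\frac1{2d}-O(1/p)\ \text{ otherwise.}\tag{6}$$

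Let $0<i,j<d$. Let $\iota$ be the least positive residue of $pi$ modulo $d$, and put $m_i=(pi-\iota)/d$ and $\Lambda=\lfloor p/2d\rfloor$. No tiling of $pi-j$ is shorter than $m_i$. For $0\le l<\Lambda$ put $\kappa=\iota-ld$. Since $u^{pi}\equiv x^{pi}(1+O(x^{-p}))$ modulo $p$,
$$[x^{pi-j}]f^{m_i+l}\equiv[x^{-j}]u^{-\kappa}=\frac\kappa j\,(x^j)_\kappa .$$
Also $m_i\equiv-\iota/d\pmod p$, so
$$\frac{\kappa}{(m_i+l)!}\equiv\frac{\iota}{m_i!}\,(-1)^l\,\frac{\Gamma(1+\kappa/d)}{\Gamma(1+\iota/d)}.$$
The Gamma quotient here is a $p$-integral rational number.

Define $W_{j\iota}(t)=t^{\iota/d}\langle\gamma_\iota,d(x^j)\rangle/\Gamma(1+\iota/d)\in\mathbb K[[t]]$. We have shown that
$$\theta_{pi-j}=\frac{\iota\,\varpi^{m_i}}{j\,m_i!}\Big(W_{j\iota}^{<\Lambda}(-\varpi)+O(\varpi^\Lambda)\Big),$$
where the superscript denotes truncation.

The series $\det(W_{j\iota})_{i,j\le k}$ depends on $p$ only through $r$. It equals $\Delta_{k,r}$ up to a nonzero constant and a power of $t$. If it is nonzero, its leading coefficient is a unit at almost all $\mathfrak p$. Finally,
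$$\sum_{i\le k}m_i=(p-1)h_k+\sum_{i\le k}(i-\iota)/d.$$
Both cases of (6) follow. ∎

## 4. The class of 1

We use the structure theorem for Schur rings over cyclic groups [EP, Theorems 4.1 and 4.2]. The *radical* of such a ring is the group of translations preserving the basic set of a generator. It is a union of basic sets.

If the radical is trivial, the ring is a tensor product of a normal ring and rings of rank two. A normal ring has as basic sets the orbits of a group $K$ of units, and the translations are normal in its automorphism group. A ring of rank two has as basic sets $\{0\}$ and its complement.

**Proposition 4.** *Let $S$ be the class of $1$. There are pairwise coprime integers $n_0\ge1$ and $n_1,\dots,n_b\ge2$, all degrees of right factors of $f$, with the following properties. The factor of degree $n_0$ is some $D_{n_0}(x,a)$, and*
$$S=\{j:\ j\bmod n_0\in K,\ \ n_1\nmid j,\dots,n_b\nmid j\},$$
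*where $K=\{1\}$ if $a=0$ and $K=\{\pm1\}$ otherwise.*

*In particular, if $-1\notin S$, then $f\in\mathbb C[x^n]$ for some $n\ge3$.*

*Proof.* Apply the structure theorem to the quotient by the radical. This gives the description of $S$ for some $K\le(\mathbb Z/n_0)^\times$. It also gives a monic right factor $B$ of degree $n=n_0$ whose Schur ring is the normal factor. Assume $n\ge2$, so that $B$ is centered.

The commutant of $\operatorname{Mon}(B)$ consists of the $K$-invariant circulant matrices. By normality, $\operatorname{Mon}(B)=\mathbb Z/n\rtimes K$.

Expand $x$ in powers of $B^{1/n}$, and write $x=\sum_{j\in K}y_j$, where $y_j$ collects the exponents congruent to $j$. The $y_j$ are Lagrange resolvents, integral over $\mathbb C[B]$. Monodromy permutes them transitively, up to $n$-th roots of unity. So $\prod y_j^n$ is a nonzero polynomial in $B$, and $\sum\deg y_j\ge0$.

But $\deg y_1=1$, and all the other degrees are negative. There are therefore two possibilities.

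* $K=\{1\}$ and $x=y_1$. Put $a=0$.
* $K=\{\pm1\}$ and $y_1y_{-1}$ is a constant $a\neq0$.

In both cases $D_n(x,a)=\sum y_j^n$ is monodromy invariant, so it equals $B$ plus a constant. ∎

**Corollary 5.** *If $f$ is not exceptional, the class $S$ of $1$ has one of two types.*

* **I($m$):** *$S=\{j:m\nmid j\}$, and $f$ has a right factor of degree $m\ge2$.*
* **II($m$):** *$S=\{j\text{ odd}:m\nmid j\}$, and $f$ is even and has a right factor of odd degree $m\ge3$.*

*Moreover, every block of $Y^f$ is the block of the class of $1$ for some left factor of $f$.*

*Proof.* Here $n_0\in\{1,2,3,4,6\}$ and $K=(\mathbb Z/n_0)^\times$. So $S$ is defined by non-divisibility by pairwise coprime degrees of right factors.

Suppose two of these degrees $n,n'$ are at least $3$. By Ritt's second theorem [S, Ch. 1], either one of the two factors is linearly equivalent to a power, or $f$ has a Dickson factor of degree $nn'\ge12$. Both are excluded. This leaves the two stated types.

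Given $0<j<d$, choose $f=f_1\circ B$ with $n=\deg B$ maximal subject to $n\mid j$. No nonlinear right factor of $f_1$ has degree dividing $j/n$. Since $f_1$ is not exceptional, $j/n$ lies in its class of $1$. Now use (4). ∎

## 5. Exceptional polynomials

Let $\xi=\sum c_j\gamma_j\otimes\gamma_{-j}$, with $c_0=0$. For $j\in\mathbb Z$ put $E(j)=c_j/\sin(\pi j/d)$, with $E(j)=0$ when $d\mid j$. Then $E(j+d)=-E(j)$, and $\xi$ is symmetric exactly when $E$ is odd. By (2) and the reflection formula,
$$[t^0]\langle\xi,d\Phi_i(x_1)\wedge d\Phi_l(x_2)\rangle=\frac{\pi il}{d}\,\beta_{il}\,\big(E(i)-E(-l)\big).\tag{7}$$

We also need a parity count. Let $d=2M$ with $M$ odd, and let $m\mid M$. Put $S=\{j\text{ odd}:m\nmid j\}$ and $I=S\cap(0,M)$. Under $j=M+2i$, multiplication by a unit $r$ becomes multiplication by $r$ on $i\in\mathbb Z/M$. The Gauss–Schering lemma for Jacobi symbols gives
$$(-1)^{|rI\cap(-I)|}=\Big(\frac rM\Big)\Big(\frac r{M/m}\Big)=\Big(\frac rm\Big).\tag{8}$$

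**Proposition 6.** *If $f$ is exceptional, then some $\Delta_{k,r}$ vanishes identically.*

*Proof.* After rescaling, we may take $B$ monic in (E1)–(E3).

*Forms (E1) and (E2).* Let $f_1=A\circ D_n(x,a)$ and $x=w+a/w$. For $f_1$, the ratio $u/w$ is a series in $w^{-n}$. Hence projection onto the exponents $\pm1\bmod n$ preserves $\mathbb C[x]$. If $a=0$, so does projection onto the exponents $1\bmod n$.

The class of $1$ for $f_1$ therefore misses some unit. So $f$ has a class $S$ with $rS\ne S$ for some unit $r$. Choose $k$ with $|S\cap[1,k]|\ne|r^{-1}S\cap[1,k]|$. The block structure of $Y$ gives $\Delta_{k,r}=0$.

*Form (E3).* First let $f=A(h^2)$ and $m=\deg h$. Take $S$ and $I$ as in (8). Then $S$ is a union of classes.

Since $f/x^d$ is a polynomial in $x^{-4}$, we have $\beta_{il}=0$ unless $4\mid i+l$. Put $E(j)=(-1)^{(j-1)/2}$ for $j\bmod d\in S$, and $E(j)=0$ otherwise. This defines a nondegenerate symmetric tensor $\xi$ on $\mathbb C^S$.

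By (7), all periods of $\xi$ have zero constant term. By (5), they contain no positive powers of $t$ either. So (3) gives $Z_S(t)^{\otimes2}\xi=\xi$. Since $Z_S(0)=1$, we have $Z_S(t)\in\mathrm{SO}(\xi)$.

The subspaces $\mathbb C^{rI}$ and $\mathbb C^{-I}$ are maximal isotropic, and $\mathrm{SO}(\xi)$ preserves each of the two families of such subspaces. Hence
$$\dim\big(Z_S(t)\mathbb C^{rI}\cap\mathbb C^{-I}\big)\equiv|rI\cap(-I)|\pmod2 .$$
As $m$ is not a square, we can choose $r$ with $(\frac rm)=-1$. The intersection is then nonzero, so $\det Y[I,rI]=0$.

For the full polynomial $c+A(h(B)^2)$, lift $r$ to a unit modulo its degree $d$. By (4), the minor just found is a factor of $\Delta_{d/2,r}$, up to a power of $e^{-ct}$. ∎

## 6. The differential Galois group

Let $S$ be a nonzero class and $V=\bigoplus_{j\in S}\mathbb C\gamma_j$. Let $G\subset\mathrm{GL}(V)$ be the differential Galois group of $Y_S$ over $\mathbb C(t)$, acting by $Y_S\mapsto Y_Sg$. We record four facts.

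**(a) $V$ is irreducible.** The connection is the Fourier transform of the direct image $f_+\mathcal O$. This direct image is a sum of $\mathcal O$ and one simple $D$-module for each nonzero class. The Fourier transform preserves simplicity, and sends $\mathcal O$ to a module supported at $0$. So the number of irreducible constituents is at most the number of blocks.

**(b) $G/G^\circ$ is generated by the monodromy $T_0=e^{-2\pi\sqrt{-1}\mu}$.** The only singular points are $0$ and $\infty$.

**(c) The Galois group of $Y$ is defined over $\mathbb Q$**, for the rational structure given by the contours $C_l-C_{l'}$. As $0$ is a regular singularity, Ramis's theorem [PS, Theorem 8.10] shows that the group is topologically generated by the exponential torus, the formal monodromy and the Stokes matrices at $\infty$. In a basis of steepest descent contours, the first is a diagonal torus and the others are integer matrices.

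**(d) After adding a constant to $f$, we have $\det Z_S=1$.** Indeed, $\det Z_S$ is entire of exponential type and has no zeros, so it equals $e^{ct}$ for some $c$. We assume this normalization from now on. Then $\det G$ is finite.

**Proposition 7.**

1. *Every $G$-invariant tensor in $V^{\otimes n}$ is a sum of invariants that are homogeneous for the weight. The periods of an invariant of weight $w$ lie in $t^{-w}\mathbb C[1/t]$.*
2. *The group $H=\mathbb C^\times G$ is connected and reductive. Its Lie algebra $\mathfrak h$ contains $\mu$ and $Z_S'(0)$.*

*Proof.* Let $\xi\ne0$ be invariant. Invariance under $T_0$ shows that only integral weights occur in $\xi$, so $n\ge2$. Its periods are rational and holomorphic on $\mathbb C^\times$, so they are Laurent polynomials.

*Step 1: expansion at $t=\infty$.* At a critical point of $f$, choose a local coordinate $v$ with $f=c+v^e$. For $0<j<e$, replace $u,d$ in (2) by $v,e$ and multiply by $e^{-ct}$. This gives a formal solution of (5). In all we obtain $d-1$ independent formal solutions, so they form a basis at $\infty$. Therefore
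$$\langle\xi,\omega\rangle=\sum_P\langle\xi_P,\omega\rangle\quad\text{for all }\omega.\tag{9}$$
Here $P$ runs over the critical points of $F$ with $F(P)=0$. Each $\xi_P$ is a combination of products of local solutions of integral weight $\sum j_i/e_i$.

*Step 2: Fermat cohomology.* We also allow $P=\infty$, with $v_i=u(x_i)$ and $e_i=d$. Put
$$U=\{F\ne0\}\subset\mathbb A^n,\qquad U_P=\Big\{v\in\mathbb G_m^n:\sum v_i^{e_i}\ne0\Big\}.$$
The $e_i$-th roots of unity act on the coordinate $v_i$. Let $\mathcal E_P\subset H^n(U_P)$ be the rational summand on which each of these $n$ groups acts without invariants.

We use the standard description of the cohomology of Fermat varieties [D, §7]. The case of unequal exponents follows from it by taking a finite quotient. The space $\mathcal E_P\otimes\mathbb C$ has one eigenline $\mathbb C\epsilon_J$ for each $J=(j_i)$ with $0<j_i<e_i$ and $w=\sum j_i/e_i\in\mathbb Z$. This line is primitive Fermat cohomology, Tate twisted twice, and has Hodge type $(n+1-w,\,w+1)$.

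By Dirichlet's integral we can normalize $\epsilon_J$ so that
$$\left[\frac{d(v_1^{\kappa_1})\wedge\dots\wedge d(v_n^{\kappa_n})}{(\sum v_i^{e_i})^\nu}\right]=\frac{\prod\Gamma(1+\kappa_i/e_i)}{(\nu-1)!}\,\epsilon_J\tag{10}$$
whenever $\kappa_i\equiv j_i\pmod{e_i}$ and $\sum\kappa_i/e_i=\nu\ge1$.

*Step 3: specialization.* We construct morphisms of mixed Hodge structures $\rho_P:H^n(U)\to\mathcal E_P$.

For finite $P$, let $\ell=\operatorname{lcm}(e_i)$ and substitute $x_i=P_i+z^{\ell/e_i}y_i$. For $P=\infty$, let $\ell=-d$ and substitute $x_i=y_i/z$. Consider the smooth variety
$$\{z^{-\ell}F\neq0\}\subset\mathbb G_m^n\times\mathbb A^1.$$
Its part $z\ne0$ maps to $U$, and its fibre $z=0$ is isomorphic to $U_P$. Define $\rho_P$ by pulling back, multiplying by $dz/z$, taking the residue along $z=0$, and projecting to $\mathcal E_P$.

In the coordinates $v_i$, this extracts the part of a form that has weighted degree zero. Regard $\xi_P$ as a functional on $\mathcal E_P\otimes\mathbb C$, using the basis dual to the $\epsilon_J$, and put $\xi_\infty=\xi$. Comparing (2) with (10) gives
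$$[t^{-\nu}]\langle\xi_P,\omega\rangle=(\nu-1)!\;\xi_P\big(\rho_P[\omega/F^\nu]\big)\qquad(\nu\ge1).$$

The classes $[\omega/F^\nu]$ span $H^n(U,\mathbb C)$. So by (9), the functional $(\xi,(-\xi_P)_P)$ annihilates the image of $H^n(U)$ in $\mathcal E_\infty\oplus\bigoplus_P\mathcal E_P$. That image is a Hodge substructure, hence is graded by $w$. Each weight component of the functional therefore annihilates it too.

*Step 4: proof of part 1.* We have shown that $\langle\xi^w,\omega\rangle$ and $\sum_P\langle\xi_P^w,\omega\rangle$ have the same coefficients of negative powers of $t$, for every $\omega$. Every $\omega$ is exact, so the first identity in (5) gives equality of the constant terms. The second then gives equality of all coefficients.

The local series lie in $t^{-w}\mathbb C[[1/t]]$. So $\langle\xi^w,\omega\rangle\in t^{-w}\mathbb C[1/t]$. In particular these periods are rational, and $\xi^w$ is invariant.

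*Step 5: proof of part 2.* By (3) and part 1, $Z_S(t)^{\otimes n}\xi^w$ is both entire and polynomial in $1/t$. So it equals $\xi^w$.

The group $G$ is reductive with finite determinant, so it is the full stabilizer of its invariants in the spaces $V^{\otimes n}$. Therefore $Z_S(t)\in G$. By part 1, $\exp(\mathbb C\mu)$ normalizes $G$.

Let $H'$ be the Zariski closure of $\mathbb C^\times\exp(\mathbb C\mu)\,G^\circ$. It is connected, and it contains $G$ by (b). It acts irreducibly, so it is reductive with scalar centre. Since $H'/G^\circ$ is abelian, $G^\circ$ contains the derived group of $H'$. Thus $H'=\mathbb C^\times G^\circ=H$. ∎

## 7. Outer symmetries

In this section $f$ is not exceptional, $d>2$, and $S$ is the class of $1$. Put $N=|S|$ and $\mathfrak g=[\mathfrak h,\mathfrak h]$.

Since $\mu$ has distinct eigenvalues, the diagonal matrices in $\mathfrak h$ form a Cartan subalgebra. The weights of $V$ are indexed by $S$ and have multiplicity one.

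By Corollary 5, $rS=S$ for every unit $r$. A field automorphism of $\mathbb C$ with $\zeta\mapsto\zeta^r$ sends $\gamma_j$ to $\gamma_{rj}$, and preserves $H$ by §6(c). Hence:

> The permutation $j\mapsto rj$ of the weights is induced by an automorphism of the root datum of $H$.

**Proposition 8.** *If one of these automorphisms is not in the Weyl group, then $N$ is even and $\mathfrak g=\mathfrak{so}_N$.*

The proof uses two explicit elements of $\mathfrak h$. It is convenient to let matrices act on row vectors. This replaces $V$ by its dual and does not affect the statement.

The algebra $\mathfrak h$ is graded by $\operatorname{ad}\mu$, with the entry $(i,j)$ in degree $j-i$. Draw an arrow $i\to j$ for each nonzero entry of a matrix. Let $X_\sigma\in\mathfrak h$ be the component of $Z_S'(0)$ of degree $d-\sigma$. By (3), its arrows are
$$i\to i+d-\sigma\qquad(i\in S,\ \ 0<\sigma-i<d,\ \ \beta_{i,\sigma-i}\ne0).$$

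Let $s$ be least with $a_s\ne0$. Since (E1) is excluded, $s<d$, and $s<m$ whenever $m\ge3$. In types I(2) and II, $s$ is even. Formula (1) gives
$$\beta_{i,s-i}=a_s,\qquad \beta_{i,2s-i}=a_{2s}+\tfrac12a_s^2\,(s-1-|s-i|).$$
We use two consequences.

* **(A)** The sources of $X_s$ are $S\cap(0,s)$. Its targets are $S\cap(d-s,d)$.
* **(B)** $\beta_{i,2s-i}$ vanishes for at most one value of $|s-i|$. If $3\le m<2s$, it vanishes exactly for $i=m$ and $i=2s-m$.

The last assertion holds because the multiples of $m$ form a union of classes.

**Lemma 9.** *Either $\mathfrak g$ is simple, or $N=4$ and $\mathfrak g=\mathfrak{so}_4$.*

*Proof.* Suppose $\mathfrak g$ has several simple ideals $\mathfrak g_a$, so that $V=\bigotimes V_a$. A homogeneous element of nonzero degree lies in a single $\mathfrak g_a$. Otherwise its components would send a suitable weight vector to two independent vectors with the same eigenvalue of $\mu$. Say $X_s\in\mathfrak g_1$.

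A *line in direction $a$* is a subset of $S$ obtained by fixing every tensor coordinate except the $a$-th. Multiplication by a unit sends lines to lines and permutes the directions.

A *fibre* is a subset obtained by fixing the first coordinate. The fibres are translates of one set, of diameter $\rho>0$. A homogeneous element of $\mathfrak g_1$ either kills a fibre or translates it onto a fibre. Elements of the other ideals preserve each fibre.

By (A), both $S\cap(0,s)$ and $S\cap(d-s,d)$ are unions of fibres. In particular $\rho\le s-2$.

**Type I(2).** Let $Q$ be the fibre of $1$, and let $\eta$ be a root of $\sum_{j\in Q}z^{j-1}$. Then $\eta\ne0,\pm1$. If $c\le d$ is even and $S\cap(0,c)$ is a union of fibres, then $\eta^c=1$. So $\eta$ has an order $n\ge3$ dividing $d$.

Since $f\notin\mathbb C[x^n]$, there is a least $\sigma<d$ with $n\nmid\sigma$ and $a_\sigma\ne0$. By (1), $\beta_{i,\sigma-i}=a_\sigma$ for all $0<i<\sigma$. So the sources of $X_\sigma$ are $S\cap(0,\sigma)$. Its arrow from $s-1$ leaves $(0,s)$, which forces $X_\sigma\in\mathfrak g_1$. Its sources are then a union of fibres. Thus $\eta^\sigma=1$, a contradiction.

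**Type I($m$), $m\ge3$.** Here $s\in S$ is the least element of its fibre. No fibre has least element $d-s$, so $d\ne2s$.

Suppose $X_{2s}\in\mathfrak g_1$. Then $s$ is not a source, since otherwise its fibre would be sent to one with least element $d-s$. By (B), $s+\rho$ is then a source. This is impossible, as the two lie in the same fibre.

So $X_{2s}$ preserves fibres, and none of its arrows enters or leaves $(0,s)$.

If $d<2s$, then $m=d$, and (B) gives the forbidden arrow $s\to d-s$.

If $d>2s$, then $s-1$ is not a source. By (B), $s-2$ is a source, which forces $d=2s+1$, and hence $m=d$. Now $\{s,s+1\}$ is a fibre, and there are arrows $1\to2\to\dots\to s-1$. So $s=3$, $d=7$, and the fibres are $\{1,2\},\{3,4\},\{5,6\}$. The two tensor factors have different dimensions, so multiplication by $2$ must preserve this partition. It does not.

**Type II, $m<2s$.** By (B), $2s-m$ is the only element of $S\cap(0,s)$ that is not a source of $X_{2s}$. Thus $X_{2s}\notin\mathfrak g_1$, so it preserves fibres. Its degree is $d-2s\ge2$, and $s\ge4$.

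The index $s-1$ cannot be a source, so $s=m-1$. The arrow from $s-3$ must stay in $(0,s)$, so $d=2m$.

The arrows now connect all of $S\cap(0,m)$. So there are exactly two tensor factors, of dimensions $2$ and $(m-1)/2$, and the fibres are the two halves of $S$. If $m=5$, then $\mathfrak g=\mathfrak{so}_4$. If $m>5$, units must preserve this partition. But multiplication by $m+2$ sends $1$ to $m+2$ and $m-2$ to $m-4$, a contradiction.

**Type II, $m>2s$, $d=2m$.** Choose a direction $a\ne1$ whose lines have the largest diameter $\rho_a$. One such line lies in $(0,s)$. On that interval, multiplication by $m+2$ is the map $j\mapsto m+2j$. The image line has diameter $2\rho_a$, so it has direction $1$.

The diameters in all directions add up to $d-2$. Hence $2m-2\le3\rho<3m/2$, which is false.

**Type II, $m>2s$, $d\ge4m$.** The set $S$ is invariant under translation by $2m$, so $\sum_{j\in S}\zeta^j=0$. Up to a root of unity, this sum is the product of the corresponding sums over one line in each direction.

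Lines in directions $a\ne1$ have diameter at most $\rho<d/8$, so their sums are nonzero. Direction $1$ is therefore the only one with vanishing sum. So every unit fixes this direction and permutes the fibres.

Let $\delta\ne0$ be a difference of two elements of a fibre. Every Galois conjugate of $\zeta^\delta$ then has argument of absolute value less than $\pi/4$. So the nonzero algebraic integer $1-\zeta^\delta$ has norm of absolute value less than $1$, a contradiction. ∎

**Lemma 10.** *The pair $(\mathfrak g,V)$ is not $(\mathfrak{sl}_{2n},\bigwedge^n\mathbb C^{2n})$ with $n\ge3$.*

*Proof.* Suppose it is. Then the elements of $S$ are the sums of the $n$-element subsets of some numbers $y_1,\dots,y_{2n}$, and these sums are distinct. In particular, two disjoint pairs of the $y_a$ never have the same difference.

A nonzero homogeneous element of nonzero degree therefore acts on $\mathbb C^{2n}$ in one of two ways. Put $R=\binom{2n-2}{n-1}\ge6$.

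* *A single arrow $a\to b$.* On $S$ this gives $R$ arrows.
* *A chain $a\to b\to c$.* On $S$ this gives $2R$ arrows, forming $R$ chains. It leaves $2\binom{2n-3}{n}$ vertices isolated. This number is $2$ for $n=3$ and at least $10$ for $n\ge4$.

If $X_s$ were of the second kind, then $(0,s)$ and $(d-s,d)$ would overlap. By (A), no vertex would be isolated. So $X_s$ is a single arrow $a\to b$, and $|S\cap(0,s)|=R$. Since $N\ge10R/3>2R+1$, we have $d>2s$.

Let $\Omega$ be the set of all integers in $(0,2s)$ in type I($m$) with $m\ge3$, and the set of odd integers in $(0,2s)$ otherwise. Its size is $2R+1$ or $2R$ respectively. Put
$$\Xi=\{i\in\Omega:\beta_{i,2s-i}=0\}.$$
By (B), $|\Xi|\le2$, and the sources of $X_{2s}$ are $\Omega\setminus\Xi$. There are more than $R$ of them. So $X_{2s}$ is of the second kind and has exactly $2R$ sources.

The intervals $(0,2s)$ and $(d-2s,d)$ then overlap, so every isolated vertex lies in $\Xi\cup(d-\Xi)$. Thus $\Xi\ne\emptyset$. Counting sources forces type I($m$) with $m\ge3$, and $\Xi=\{s\}$. Counting isolated vertices forces $n=3$.

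So $s=7$, and $m\ge14$ by (B). From $20=N=(m-1)d/m$ we get $d=m=21$.

The diagonal matrices with entries $j$ and $(2j\bmod21)$ both lie in $\mathfrak h$. Hence so does the indicator function of $j>10$. An additive function on the $3$-subsets of a $6$-set that takes just two values depends only on whether one fixed index is present.

The indices $1,\dots,6$ are the subsets containing $a$ but not $b$. So $1,\dots,10$ are either all the subsets containing $a$, or all the subsets omitting $b$. In either case $\{7,8,9,10\}$ is a translate of $\pm\{y_c:c\ne a,b\}$. This gives two disjoint pairs with the same difference, a contradiction. ∎

*Proof of Proposition 8.* By Lemma 9 we may assume that $\mathfrak g$ is simple. The hypothesis gives a nontrivial diagram automorphism fixing the highest weight of $V$.

Howe [H, Theorem 4.6.3] classified the irreducible representations of simple Lie algebras with all weight multiplicities equal to one. The nontrivial ones are:

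* exterior and symmetric powers of the standard representation in type $A$, and their duals;
* the standard representations in types $B$, $C$, $D$, and the spin and half-spin representations;
* the third fundamental representation of $C_3$;
* the representations of dimensions $7$, $27$, $56$ of $G_2$, $E_6$, $E_7$.

Those fixed by a nontrivial diagram automorphism are $\bigwedge^n\mathbb C^{2n}$ with $n\ge2$, the standard representations in type $D$, and the half-spin representations of $D_4$. Lemma 10 excludes the first for $n\ge3$. In every remaining case the image is $\mathfrak{so}_N$ with $N$ even. ∎

## 8. Proof of the main results

**Proposition 11.** *Let $f$ be non-exceptional, and let $S$ be the class of $1$. Then $\det Y[I,rI]\ne0$ for every $I\subset S$ and every unit $r$.*

*Proof.* The case $d=2$ is trivial. For $d>2$, we claim that every permutation $j\mapsto rj$ lies in the Weyl group of $H$.

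Suppose not. By Proposition 8, $N$ is even and $G^\circ=\mathrm{SO}(\xi)$ for a nondegenerate symmetric tensor $\xi$.

The line $\mathbb C\xi$ is stable under $\mu$, and $S=d-S$. So $\xi$ has weight one, say $\xi=\sum_{j\in S}c_j\gamma_j\otimes\gamma_{-j}$ with all $c_j\ne0$. It is fixed by $T_0$, hence by $G$. By Proposition 7, its periods have zero constant term. So (7) gives
$$E(i)=E(-l)\quad\text{whenever }\beta_{il}\ne0 .$$
The function $E$ has period $2d$, and $E(-1)=-E(1)\ne0$.

Now consider the polynomial $f^2$. It has degree $2d$, the same $u$, and the same $\beta_{il}$. So $E$ is constant on its classes, and $-1$ is not in its class of $1$. By Proposition 4, $f^2\in\mathbb C[x^n]$ for some $n\ge3$.

Thus $f(\zeta_nx)=\pm f(x)$. Since (E1) is excluded, the sign is negative and $n=4$:
$$f(\sqrt{-1}\,x)=-f(x).$$
In particular $f$ is even and $d\equiv2\pmod4$. Since $N$ is even, $S$ has type II($m$).

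Let $h$ be the monic right factor of degree $m$ with $h(0)=0$. Such a factor is unique, so $h(\sqrt{-1}\,x)=(\sqrt{-1})^mh(x)$. It follows that $h=x^eR(x^4)$ with $e$ odd, and that $f=A(h^2)$ with $A$ odd.

Since (E3) is excluded, $m$ is a square. By (8), every $j\mapsto rj$ is then a signed permutation with an even number of sign changes. So it lies in the Weyl group of $\mathrm{SO}(\xi)$. This contradiction proves the claim.

By the claim, there is $g\in G$ with $g\gamma_j\in\mathbb C^\times\gamma_{rj}$ for all $j\in S$. As an automorphism of the Picard–Vessiot field, $g$ sends the nonzero principal minor $\det Y[I,I]$ to a constant multiple of $\det Y[I,rI]$. So the latter is nonzero. ∎

*Proof of Theorem 1.* Suppose $f$ is not exceptional. Then no left factor of $f$ is exceptional. By Corollary 5, each $\Delta_{k,r}$ is, up to sign, a product of minors covered by Proposition 11. So it is nonzero, and Proposition 3 gives part 1.

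Propositions 6 and 3 give part 2. In that case no limit exists, because the polygon equals HP for $p\equiv1\pmod d$. ∎

*Proof of Corollary 2.* A global permutation factor prevents convergence by [OY]. Conversely, suppose the limit does not exist, so that $f$ is exceptional.

Under either hypothesis (E3) is impossible. So $f$ has a factor $x^\ell$ with $\ell\ge3$ prime, or a factor $D_\ell(x,a)$ with $\ell\ge5$ prime. Decompositions descend to $\mathbb Q$ up to linear maps [S, Ch. 1], so we may take this factor over $\mathbb Q$. It permutes $\mathbb F_p$ for almost all $p\equiv2\pmod\ell$, so it is a global permutation polynomial. ∎
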